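# $C^1$ regularity and the Liouville property of absolute minimizers in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a convex and coercive Hamiltonian on $\mathbb R^3$ that is smooth of power type $a$ and convex of power type $b$, where $1<a\le 2\le b<2a$. We prove that every absolute minimizer of $H$ is $C^1$, and that every entire absolute minimizer with linear growth is affine. If $H$ is locally strongly convex and concave, then absolute minimizers are $C^{1,\theta}$. The Hamiltonian need not be close to a quadratic form at any scale. The proof turns a failure of regularity into a contact between two solutions along a long segment, and rules out this contact by a planar argument.

## 1. Introduction

Let $n\ge2$, and let $H:\mathbb R^n\to\mathbb R$ be convex and coercive. Following Aronsson [1], a locally Lipschitz function $u$ on a domain $\Omega\subset\mathbb R^n$ is an *absolute minimizer* of $H$, written $u\in AM_H(\Omega)$, if
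$$\operatorname*{ess\,sup}_U H(Du)\le \operatorname*{ess\,sup}_U H(Dv)$$
for every open $U\Subset\Omega$ and every $v\in W^{1,\infty}_{\rm loc}(U)\cap C(\overline U)$ that agrees with $u$ on $\partial U$. For $H(p)=|p|^2$ these are the infinity harmonic functions.

For infinity harmonic functions, Crandall–Evans [4] proved the *linear approximation property*: at each point $x$, every sequence of radii tending to zero has a subsequence $r_j$ for which
$$r_j^{-1}\big(u(x+r_jy)-u(x)\big)\to e\cdot y\quad\text{uniformly for }|y|\le1,\tag{1.1}$$
for some vector $e$. In the plane, Savin [13] obtained $C^1$ regularity and Evans–Savin [6] obtained $C^{1,\theta}$ regularity. Xu [15] recently reached the optimal exponent $1/3$. In higher dimensions, Evans–Smart [7] proved everywhere differentiability, and a recent preprint of OpenAI [11] proves $C^{1,\theta}$ regularity.

For other Hamiltonians, Wang–Yu [14] extended Savin's theorem to uniformly convex $H\in C^2(\mathbb R^2)$. Fa–Wang–Zhou [9] then identified the optimal hypothesis in the plane:

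**(A)** no level set of $H$ contains a line segment.

They showed that (A) implies (1.1) in every dimension. For $n=2$ they showed that it also implies $C^1$ regularity and the Liouville property. For $n\ge3$, Fa–Miao–Zhou [8] proved everywhere differentiability when $H$ is locally strongly convex and concave. They left open $C^1$ regularity, $C^{1,\theta}$ regularity and the Liouville property.

This paper settles these three questions in dimension three. The first and the third are settled under the following weaker hypothesis.

**(A′)** $H\in C^1(\mathbb R^3)$, and for each $R>0$ there are $\Lambda\ge1$ and exponents $1<a\le2\le b<2a$ such that
$$\Lambda^{-1}|q-p|^b\le H(q)-H(p)-DH(p)\cdot(q-p)\le\Lambda|q-p|^a\qquad\text{for }|p|,|q|\le R.\tag{1.2}$$

The locally strongly convex and concave Hamiltonians are those with $a=b=2$.

**Theorem 1.1.** *Let $H:\mathbb R^3\to\mathbb R$ be convex and coercive, and assume* (A′). *Then:*

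**(C)** *for every domain $\Omega\subset\mathbb R^3$, every $u\in AM_H(\Omega)$ belongs to $C^1(\Omega)$;*

**(D)** *every $u\in AM_H(\mathbb R^3)$ with $|u(x)|\le C(1+|x|)$ is affine.*

**Theorem 1.2.** *Let $H:\mathbb R^3\to\mathbb R$ be coercive, and locally strongly convex and concave. For every $K\ge1$ there are $\theta\in(0,1)$ and $C>0$, depending only on $H$ and $K$, such that every $K$-Lipschitz $u\in AM_H(B(0,2))$ satisfies*
$$|Du(x)-Du(y)|\le C|x-y|^\theta\qquad\text{for }x,y\in B(0,1).$$

For norms these results take the following form.

**Corollary 1.3.** *Let $\|\cdot\|$ be a norm on $\mathbb R^3$ whose moduli of smoothness and convexity have power types $a$ and $b$, with $1<a\le2\le b<2a$. Then* (C) *and* (D) *hold for $H(p)=\|p\|$. If $a=b=2$, the absolute minimizers are locally $C^{1,\theta}$.*

**Remark 1.4.** a) Condition (A′) holds for every locally strongly convex $H\in C^{1,\gamma}_{\rm loc}$, however small $\gamma>0$ is. Corollary 1.3 applies to the $l_\alpha$-norms with $1<\alpha<4$.

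b) The argument of [11] uses the linearity of $DH$, through a midpoint estimate and variance-penalized envelopes. In Theorem 1.2, $D^2H$ may be discontinuous and its eigenvalues may have an arbitrarily large ratio. The blow-ups of $H$ can therefore be far from every quadratic form. For $H(p)=|p|^2$, our argument is an independent proof of the case $n=3$ of [11].

c) Some form of (A) is necessary for (C) and (D); see [9, Section 4]. We do not prove that (A) alone suffices in $\mathbb R^3$, and we make no claim for $n\ge4$. The dimension is used in Step 4, and the inequality $b<2a$ in Step 5, of the proof of Theorem 4.1.

### 1.1. Outline of the proofs

In view of (1.1), the main task is to show that $Du$ is uniformly close to $e$ whenever $u$ is uniformly close to $e\cdot x$. This is Theorem 5.1. If it fails, doubling the variables and rescaling produce two absolute minimizers with $u_1(0)=u_2(0)$ and
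$$u_1(x+z)-u_2(x)\le p\cdot z+|z'|^2-\epsilon z_3^2+\epsilon^2$$
on a very large ball, where $z=(z',z_3)$. Theorem 4.1 shows that no such pair exists. Its proof has four parts.

(a) The contact between $u_1$ and $u_2$ spreads along a long segment in the direction $DH(p)$.

(b) Tilting the inequality in $z_3$ yields a second contact segment, parallel to the first.

(c) Because of the term $-\epsilon z_3^2$, maximizing and minimizing in $x_3$ gives an ordered subsolution and supersolution of two variables. In the plane, the two segments are walls that steep gradient flows cannot cross. Both functions are therefore almost affine between the segments.

(d) Thus $u_1$ almost touches an affine function from below along a segment, while separating from it quadratically in $x_3$. A quantitative strong maximum principle excludes this.

All losses are powers of $\epsilon$. This is what allows us to treat every small scale at once.

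Several tools come from earlier work. Doubling with a concave penalty is due to Ishii–Lions [10]. Regularization by Hamilton–Jacobi flows comes from Armstrong–Smart [3] and Armstrong–Crandall–Julin–Smart [2]. The random walk in (a) is a version of tug-of-war [12], and a similar walk propagates contact in [11]. Planar obstructions to gradient flows go back to Savin [13]. Part (d) follows the cone arguments of Crandall–Evans–Gariepy [5], and the anisotropic scaling in Section 6 is that of [6].

## 2. Preliminaries

Write $B_r=B(0,r)$. Fix $K,\Lambda\ge1$ and $1<a\le2\le b<2a$. Let $\mathscr H=\mathscr H(K,\Lambda,a,b)$ be the set of strictly convex, coercive $H\in C^1(\mathbb R^3)$ with $H(0)=0$ that satisfy (1.2) and $|DH|\le\Lambda$ on $\overline B_{K+2}$. Up to an additive constant, a coercive Hamiltonian satisfying (A′) lies in such a class for every $K$.

Unless stated otherwise, $H\in\mathscr H$, and $C,c>0$ depend only on $K,\Lambda,a,b$. Lipschitz functions on balls are extended to $\mathbb R^3$ with the same Lipschitz constant.

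By (1.2), $DH$ is Hölder continuous on $\overline B_{K+1}$, uniformly over $\mathscr H$, and
$$(DH(q)-DH(p))\cdot(q-p)\ge c|q-p|^b\qquad\text{for }|p|,|q|\le K+1.\tag{2.1}$$
Set
$$V=\Lambda+1,\qquad L(v)=\max_{|q|\le K+2}\{q\cdot v-H(q)\},\qquad a'=\frac a{a-1},\qquad b'=\frac b{b-1}.$$
If $|q|\le K+1$, $\nu=DH(q)$ and $|v|\le V$, then
$$c|v-\nu|^{a'}\le L(v)+H(q)-q\cdot v\le C|v-\nu|^{b'}.\tag{2.2}$$
Indeed, the middle term is the maximum over $|q'|\le K+2$ of
$$(q'-q)\cdot(v-\nu)-\big[H(q')-H(q)-\nu\cdot(q'-q)\big].$$
The upper bound follows from (1.2) and Young's inequality. For the lower bound, take $q'-q=c|v-\nu|^{a'-2}(v-\nu)$.

For continuous $f$ and $t>0$ define
$$T^tf(x)=\max_{|v|\le V}\{f(x+tv)-tL(v)\},\qquad T_tf(x)=\min_{|v|\le V}\{f(x-tv)+tL(v)\},$$
$$S^+_tf=\frac{T^tf-f}{t},\qquad S^-_tf=\frac{f-T_tf}{t}.$$
Both families are semigroups, and $T^tT_tf\le f\le T_tT^tf$.

If $f$ is $K$-Lipschitz, these are the usual Hamilton–Jacobi flows built from the convex conjugate $H^*$. To see this, note that for $R\ge K$ the conjugate of $H|_{\overline B_R}$ is the infimal convolution of $H^*$ with $R|\cdot|$. Replacing $H^*$ by it does not change the flows of $f$. Moreover, every optimal $v$ equals $DH(q)$ for some $|q|\le K$. In particular, *the flows of a $K$-Lipschitz function depend only on $H|_{\overline B_K}$*.

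We use three known results. They hold for all convex, coercive $H$ satisfying (A).

- **Convexity criterion** ([2, Theorem 4.8]; see also [9, Lemma 2.7]). A bounded, locally Lipschitz $u$ belongs to $AM_H(\Omega)$ if and only if the following holds. For every $U\Subset\Omega$ there is $\delta>0$ such that, for all $x\in U$, the map $t\mapsto T^tu(x)$ is convex and $t\mapsto T_tu(x)$ is concave on $[0,\delta]$.
- **Linear approximation** ([9, Theorem 1.1]). Every absolute minimizer satisfies (1.1).
- **Linear growth** ([9, Corollary 2.10]). An entire absolute minimizer with linear growth is globally Lipschitz.

**Lemma 2.1.** *Let $u\in AM_H(B)$ be $K$-Lipschitz, where $B$ is a ball. If $\overline B(x,Vt_0)\subset B$, then $t\mapsto T^tu(x)$ is convex and $t\mapsto T_tu(x)$ is concave on $[0,t_0]$.*

*Proof.* We have
$$T^{s+t}u(x)=\max_{|v|\le V}\{T^tu(x+sv)-sL(v)\}.$$
By the convexity criterion, this is convex in $t\in[0,\delta]$, with one $\delta$ for all $s\in[0,t_0]$. Convexity on these overlapping intervals gives the first assertion. The second is symmetric. ∎

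**Definition 2.2.** Let $\sigma>0$. A continuous function $f$ is a *$\sigma$-subsolution* at $x$ if
$$S^-_tf(x)\le S^+_{t'}f(x)\qquad\text{for all }t,t'\in(0,\sigma].$$
A continuous function $h$ is a *$\sigma$-supersolution* at $x$ if $S^+_th(x)\le S^-_{t'}h(x)$ for all $t,t'\in(0,\sigma]$.

**Lemma 2.3.** *Let $u$ be as in Lemma 2.1. Then $T^\sigma u$ and $T_\sigma u$ are $K$-Lipschitz and differ from $u$ by at most $C\sigma$. If $\overline B(x,2V\sigma)\subset B$, they are respectively a $\sigma$-subsolution and a $\sigma$-supersolution at $x$.*

*Proof.* The first assertion is immediate from the definitions. For the second, $T_tT^\sigma u\ge T^{\sigma-t}u$, so Lemma 2.1 gives, at $x$,
$$S^-_t(T^\sigma u)\le\frac{T^\sigma u-T^{\sigma-t}u}{t}\le\frac{T^{\sigma+t'}u-T^\sigma u}{t'}=S^+_{t'}(T^\sigma u).$$
The case of $T_\sigma u$ is symmetric. ∎

**Lemma 2.4.** *Let $t\le\sigma$, let $v$ be optimal for $T^tf(x)$, and put $x^+=x+tv$. If $f$ is a $\sigma$-subsolution at $x^+$, then*
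$$f(x^+)=f(x)+t\big(S_t^+f(x)+L(v)\big),\qquad S^+_{t'}f(x^+)\ge S^+_tf(x)\quad\text{for all }t'\le\sigma.$$

*Proof.* The identity is the optimality of $v$. Using $v$ as a competitor for $T_tf(x^+)$ gives $S^-_tf(x^+)\ge S^+_tf(x)$. Now apply Definition 2.2. ∎

We call a sequence obtained by iterating $x\mapsto x^+$ an *ascending chain* with step $t$.

Finally, for $|q|\le K+1$, *normalizing at $q$* means making the replacements
$$H\to H(q+\cdot)-H(q),\qquad L(v)\to L(v)+H(q)-q\cdot v,\qquad f\to f-q\cdot x,$$
the last one for every function under consideration. This lowers all slopes $S_t^\pm$ by $H(q)$, so it preserves Definition 2.2. After normalizing, with $\nu$ the value of the original $DH$ at $q$, (2.2) reads
$$c|v-\nu|^{a'}\le L(v)\le C|v-\nu|^{b'}\qquad\text{for }|v|\le V.\tag{2.3}$$

## 3. Propagation of contact along segments

The next result says that two functions which almost touch, with a prescribed common gradient, stay in almost contact along a long segment. Put $\gamma=1/(4a')$.

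**Proposition 3.1.** *There is $C_0\ge1$ with the following property. Let $|q|\le K+1$, $\nu=DH(q)$, $\ell\ge0$ and $0<\sigma\le1/(2V)$. Let $I=x_0+[-\ell,\ell]\nu$, and let $U$ be the closed $(V+1)\sigma$-neighborhood of $I$. Let $f$ and $h$ be $K$-Lipschitz, and respectively a $\sigma$-subsolution and a $\sigma$-supersolution in $U$. Assume that*
$$f(y)-h(x)\le q\cdot(y-x)+3|y-x|^2\qquad\text{for }x,y\in U,\ |x-y|\le1.\tag{3.1}$$
*Suppose that $\beta>0$ satisfies $h(x_0)-f(x_0)\le\beta$ and*
$$E(\ell,\beta):=C_0(1+\ell)^2\beta^\gamma\le\sigma.$$
*Then, for all $x\in I$,*
$$0\le h(x)-f(x)\le E(\ell,\beta),\qquad |h(x)-h(x_0)-q\cdot(x-x_0)|\le E(\ell,\beta).$$

*Proof.* Normalize at $q$. Put $g=h-f$, so that $g\ge0$ in $U$. Let $t=\beta^\gamma$ and $t'=\sqrt\beta$, so that $t'\le t\le\sigma$.

*One step.* Let $x$ be within distance $\sigma$ of $I$, with $g(x)\le8\beta$. Choose $v^+$ optimal for $T^tf(x)$ and $v^-$ optimal for $T_th(x)$, and put $x^\pm=x\pm tv^\pm$. Slopes below are evaluated at $x$. By optimality,
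$$g(x^+)-g(x)\le t(S^+_th-S^+_tf),\qquad g(x^-)-g(x)\le t(S^-_tf-S^-_th).$$
Adding these and using Definition 2.2 gives
$$g(x^+)+g(x^-)\le2g(x).\tag{3.2}$$

Since $f\le h$, we also have
$$S^+_tf\le S^+_th+\frac{g(x)}t\le S^-_th+\frac{g(x)}t\le S^-_tf+\frac{2g(x)}t\le S^+_tf+\frac{2g(x)}t.\tag{3.3}$$
By (3.1), together with $L\ge0$ and $L(\nu)=0$,
$$S^-_tf\le S^+_{t'}f\le\frac{8\beta}{t'}+Ct',\qquad S^-_th\ge S^+_{t'}h\ge\frac{h(x+t'\nu)-h(x)}{t'}\ge-\frac{8\beta}{t'}-Ct'.$$
Hence all four slopes in (3.3) have absolute value at most $C\sqrt\beta$.

Next, (3.3) gives $T^th(x)\le T^tf(x)+2g(x)$. Thus, for $|v|\le V$,
$$h(x+tv)-tL(v)\le f(x^+)-tL(v^+)+16\beta.$$
Combining this with (3.1) yields
$$L(v^+)-L(v)\le\frac{16\beta}t+3t|v-v^+|^2.$$
Take $v=v^++\lambda(\nu-v^+)$ with $\lambda=t'/t$. Convexity gives $L(v)\le(1-\lambda)L(v^+)$, and so $L(v^+)\le C\sqrt\beta$. The symmetric argument gives $L(v^-)\le C\sqrt\beta$.

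These bounds control $v^\pm-\nu$ through (2.3). They also control the increments
$$f(x^+)-f(x)=t\big(S_t^+f+L(v^+)\big),\qquad h(x^-)-h(x)=-t\big(S_t^-h+L(v^-)\big).$$
Since $g(x^+)\le16\beta$ by (3.2), we conclude that
$$|x^\pm-(x\pm t\nu)|+|h(x^\pm)-h(x)|\le Ct\beta^{2\gamma}.\tag{3.4}$$

*Iteration.* Put $n=\lfloor\ell/t\rfloor$. If $n=0$, the Lipschitz bounds give the conclusion. Otherwise let $W_k$ be a simple random walk with $W_0=0$. Set $X_0=x_0$, and let $X_{k+1}=X_k^\pm$ according as $W_{k+1}-W_k=\pm1$. Stop at the first $k$ for which $|W_k|=n$, or $k=8n^2$, or $g(X_k)>8\beta$.

Up to and including that time, (3.4) gives inductively
$$|X_k-x_0-tW_k\nu|+|h(X_k)-h(x_0)|\le Cn^2t\beta^{2\gamma}\le C\ell^2\beta^\gamma.\tag{3.5}$$
For large $C_0$ the right side is at most $\sigma$, so each step is admissible.

By (3.2), the stopped process $g(X_k)$ is a nonnegative supermartingale. It therefore exceeds $8\beta$ with probability at most $1/8$. The exit time of $W$ from $(-n,n)$ has mean $n^2$, so it exceeds $8n^2$ with probability at most $1/8$. The exit occurs at $n$ with probability $1/2$.

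Hence some trajectory reaches $W_k=n$ while keeping $g(X_k)\le8\beta$. Along it, $W$ takes every integer value from $0$ to $n$. By (3.5) and the Lipschitz bounds, the conclusion holds on $x_0+[0,\ell]\nu$ once $C_0$ is large. The other half of $I$ is treated in the same way. ∎

Proposition 3.1 applies equally after a normalization, since the normalization can be undone.

## 4. Exclusion of concave contact

**Theorem 4.1.** *There is $N=N(a,b)\ge3$ with the following property. For each $\nu_0\in(0,1]$ there is $\epsilon_*>0$, depending only on $\nu_0,K,\Lambda,a,b$, such that the following is impossible:*

*$0<\epsilon<\epsilon_*$, $|p|\le K+\frac12$, $|DH(p)|\ge\nu_0$, and $u_1,u_2\in AM_H(B_{2\epsilon^{-N}})$ are $K$-Lipschitz functions with $u_1(0)=u_2(0)$ and*
$$u_1(x+z)-u_2(x)\le p\cdot z+|z'|^2-\epsilon z_3^2+\epsilon^2\qquad\text{for }|x|\le\epsilon^{-N},\ |z|\le4.\tag{4.1}$$

*Proof.* Here constants may also depend on $\nu_0$, and $\epsilon$ is small enough for each estimate below. Put
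$$\mu=\frac{2a-b}{b-1}\in(0,2],\qquad r=\epsilon^2,\qquad\sigma=\epsilon^3,\qquad\zeta=\epsilon^{6/\mu},\qquad d=\tfrac12\epsilon\zeta^2.$$
Choose the remaining parameters in the following order, where $E$ is as in Proposition 3.1.

1. Set $\ell_3=1/d$, and choose $\beta_3$ with $E(\ell_3,\beta_3)\le\epsilon d$.
2. Choose $\delta$ with $\delta^{(b'-1)/2}\le\beta_3^4$. Set $t=\delta^3$ and $\ell_2=1/(\epsilon\delta)$, and choose $\beta_2$ with $E(\ell_2,\beta_2)\le t$.
3. Set $\kappa=\epsilon^2\beta_2$ and $\ell_1=\kappa^{-b-1}$, and choose $\beta_1$ with $E(\ell_1,\beta_1)\le\kappa$.
4. Set $\ell_0=\ell_1/(\epsilon^2\beta_1)$, and choose $\beta_0$ with $E(\ell_0,\beta_0)\le\kappa^2$.
5. Set $R=\ell_0/\epsilon$, and choose $N$ with $\epsilon^{-N}\ge2R/\beta_0$.

For small $\epsilon$, the numbers $\delta$ and $\beta_i$ can be taken to be powers of $\epsilon$ with exponents depending only on $a,b$. Thus $N$ depends only on $a,b$. All four bounds on $E$ are smaller than $\sigma$.

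Suppose that $u_1,u_2$ exist.

**Step 1. Regularization.** Put $\Psi(z)=2|z'|^2-\frac\epsilon2z_3^2$ and
$$F(x,z)=T^\sigma u_1(x+z)-T_\sigma u_2(x)-p\cdot z-\Psi(z).$$
By (4.1) and Lemma 2.3,
$$F(x,z)\le C\epsilon^2-|z'|^2-\tfrac\epsilon2z_3^2,\qquad F(0,0)\ge-C\epsilon^2.$$
Let $F_j$ be the maximum of $F$ over $|x|\le jR$, $|z|\le4$. These numbers are nondecreasing and lie in $[-C\epsilon^2,C\epsilon^2]$. Hence $F_{j+1}-F_j\le\beta_0$ for some $1\le j\le1/\beta_0$.

Let $(\bar x,\bar z)$ attain $F_j$. Then $|\bar z|\le C\sqrt\epsilon$. Set $\bar p=p+D\Psi(\bar z)$ and $\nu=DH(\bar p)$, so that $|\nu|\ge\nu_0/2$. Normalize the functions
$$T^\sigma u_1(\bar x+\bar z+\cdot)\qquad\text{and}\qquad T_\sigma u_2(\bar x+\cdot)$$
at $\bar p$, and add suitable constants. Since $\Psi$ is quadratic, we obtain a $\sigma$-subsolution $f$ and a $\sigma$-supersolution $h$ in $B_{R+4}$ with
$$f(x+z)-h(x)\le\Psi(z)\quad\text{for }|x|\le R,\ |z|\le3,\qquad h(0)=0,\qquad f(0)\ge-\beta_0.\tag{4.2}$$
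From now on $H$ and $L$ are normalized, so (2.3) holds and $DH(0)=\nu$. Put $g=h-f$, which is nonnegative in $B_R$.

**Step 2. The first segment.** Proposition 3.1 gives
$$|h|\le\kappa^2,\qquad g\le\kappa^2\qquad\text{on }[-\ell_0,\ell_0]\nu.\tag{4.3}$$
Taking $x=0$ and $z=\nu/|\nu|$ in (4.2), we find
$$-2\kappa^2\le2|z'|^2-\tfrac\epsilon2(1-|z'|^2).$$
Therefore $|\nu'|\ge c\sqrt\epsilon$. After a rotation about $e_3$, we have $\nu=(\nu_1,0,\nu_3)$ with $\nu_1\ge c\sqrt\epsilon$.

Use the coordinates
$$x=s\nu+ye_2+\tau e_3.$$
Here $y=x_2$ and $s=x_1/\nu_1$, and both $s$ and $\tau$ are $C/\sqrt\epsilon$-Lipschitz functions of $x$. In the box
$$\mathcal C=\{|s|\le\ell_0,\ |y|\le2r,\ |\tau|\le1\},$$
(4.2) and (4.3) give
$$f\le Cr-\tfrac\epsilon2\tau^2,\qquad h\ge-Cr+\tfrac\epsilon2\tau^2,\qquad |f|+|h|\le C(r+|\tau|).\tag{4.4}$$
Since $r=\epsilon^2$, we obtain two facts:

- On each vertical segment of $\mathcal C$, the maximum of $f$ and the minimum of $h$ are attained only where $|\tau|\le1/8$.
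- Every point of $\mathcal C$ with $g\le r$ has $|\tau|\le1/8$.

**Step 3. A second segment.** We claim that there is $x^1\in\mathcal C$, with coordinates $(s^1,y^1,\tau^1)$, such that
$$g(x^1)\le\beta_2,\qquad |s^1|\le\ell_0/2,\qquad r/2\le|y^1|\le r.\tag{4.5}$$
Consider the tilted function
$$G(x,z)=f(x+z)-h(x)+\kappa z_3-3|z'|^2.$$
By (4.2), $G\le\kappa z_3-|z'|^2-\frac\epsilon2z_3^2$ and $G(0,0)\ge-\kappa^2$. Let $G_j$ be its maximum over $|z|\le3$ and
$$x\in\mathcal C_j:=\{|s|\le j\ell_1/\epsilon,\ |y|\le r,\ |\tau|\le1\}.$$
As in Step 1, there is $1\le j\le1/\beta_1$ with $G_{j+1}-G_j\le\beta_1$. Note that $|s|\le\ell_0/2$ in $\mathcal C_{j+1}$.

Let $(\hat x,\hat z)$ attain $G_j$. Then $|\hat z|\le C\kappa/\epsilon$. Define
$$P=(6\hat z',-\kappa),\qquad\hat\nu=DH(P),\qquad\hat f=f(\cdot+\hat z)-G_{j+1}+\kappa\hat z_3-3|\hat z'|^2.$$
Then $\kappa\le|P|\le C\kappa/\epsilon$, $|\hat\nu|\ge\nu_0/4$ and $|\hat f-f|\le C\kappa/\epsilon$. Moreover $h(\hat x)-\hat f(\hat x)\le\beta_1$, and
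$$\hat f(x+z)-h(x)\le P\cdot z+3|z'|^2\qquad\text{for }x\in\mathcal C_{j+1},\ |z|\le2.$$
In particular, $g(\hat x)\le\beta_1+C\kappa/\epsilon\le\beta_2$. If $|y(\hat x)|\ge r/2$, we take $x^1=\hat x$.

Otherwise, $\hat x$ lies in the open set $\{|y|<r/2,\ |\tau|<1/2\}$. Let $\lambda$ be the largest number in $(0,\ell_1]$ such that $\hat x+(-\lambda,\lambda)\hat\nu$ lies in this set. The $(V+1)\sigma$-neighborhood of the closed segment is contained in $\mathcal C_{j+1}$. Apply Proposition 3.1 to $\hat f$ and $h$ with $q=P$. For $|\xi|\le\lambda$ it gives
$$g(\hat x+\xi\hat\nu)\le\kappa+C\kappa/\epsilon\le\beta_2,\qquad |h(\hat x+\xi\hat\nu)-h(\hat x)-\xi P\cdot\hat\nu|\le\kappa.\tag{4.6}$$

Suppose that $\lambda=\ell_1$. Since $h$ is bounded in $\mathcal C$, (4.6) gives $|P\cdot\hat\nu|\le C/\ell_1$. Since $y$ and $\tau$ stay bounded along the segment, $\hat\nu$ is within $C/\ell_1$ of a multiple $k\nu$, and necessarily $|k|\ge c$. It follows that $|P\cdot\nu|\le C/\ell_1$ as well. Then (2.1) yields
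$$c\kappa^b\le P\cdot(\hat\nu-\nu)\le C/\ell_1=C\kappa^{b+1},$$
which is false.

Thus $\lambda<\ell_1$, and one endpoint of the segment has $|y|=r/2$ or $|\tau|=1/2$. The second alternative is excluded by (4.6) and Step 2. This endpoint satisfies (4.5).

After reversing $e_2$ if necessary, assume $y^1>0$. Proposition 3.1, applied to $f$ and $h$ at $x^1$, gives $g\le t$ on $x^1+[-\ell_2,\ell_2]\nu$. By (4.3), $g\le t$ also on $[s^1-\ell_2,s^1+\ell_2]\nu$. We call these two segments the *walls*. Both lie in $\{|\tau|\le1/8\}$.

**Step 4. Flatness between the walls.** For $|s|\le\ell_0$ and $|y|\le2r$ define
$$M(x)=\max_{|\tau'|\le1}f(s\nu+ye_2+\tau'e_3),\qquad m(x)=\min_{|\tau'|\le1}h(s\nu+ye_2+\tau'e_3).$$
These functions do not depend on $x_3$, and $|M|,|m|\le1$ by (4.4). We shall prove that
$$|M|,\ |m|\le\beta_3^3\qquad\text{if }0\le y\le y^1\text{ and }|s-s^1|\le\ell_2/4.\tag{4.7}$$
It suffices to treat $M$. Indeed, $f,h$ may be replaced by $-h(-\cdot),-f(-\cdot)$, which exchanges their roles.

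First, $M$ is a $\sigma$-subsolution where $|y|\le3r/2$ and $|s|\le\ell_0-1$. To check this at $x$, translate $x$ vertically so that $f(x)=M(x)$ and $|\tau(x)|\le1/8$. Then $f\le M$ on $\overline B(x,V\sigma)\subset\mathcal C$. For $t_1,t_2\le\sigma$ it follows that
$$S^-_{t_1}M(x)\le S^-_{t_1}f(x)\le S^+_{t_2}f(x)\le S^+_{t_2}M(x).$$

Second, $M$ has small slope next to the walls. Let $x_w$ lie on a wall, and let $x$ satisfy $s(x)=s(x_w)$ and $|y(x)-y(x_w)|\le Vt$. Then
$$M(x)\ge f(x_w)-Ct\ge h(x_w)-Ct.$$
If $|\tilde x-x|\le V\sqrt t$, apply (4.2) to $x_w$ and to the point where $M(\tilde x)$ is attained. This gives $M(\tilde x)\le h(x_w)+Ct$. Since $L\ge0$,
$$S^+_{\sqrt t}M(x)\le C\sqrt t<\delta.\tag{4.8}$$

Third, we claim that
$$S^+_tM\le\delta\qquad\text{if }0\le y\le y^1\text{ and }|s-s^1|\le\ell_2/2.\tag{4.9}$$
If this fails at some point, start there an ascending chain for $M$ with step $t$. By Lemma 2.4, each step increases $M$ by at least $t\delta$, and $S^+_{\sqrt t}M>\delta$ at every subsequent point.

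Each step has length at most $Vt$. By (4.8), the chain therefore cannot leave $\{0\le y\le y^1\}$ while $|s-s^1|\le\ell_2$. In $\lceil3/(t\delta)\rceil$ steps, $s$ changes by at most $C/(\delta\sqrt\epsilon)<\ell_2/2$. So the chain can take that many steps, and $M$ increases by at least $3$. This contradicts $|M|\le1$ and proves (4.9).

Now let $x$ be as in (4.7). Choose a multiple $T$ of $t$ in $[\delta^{-1/2},2\delta^{-1/2}]$. By (4.9), a step of velocity $v$ and duration $t$ that starts in the region of (4.9) raises $M$ by at most $t(\delta+L(v))$.

Sum this bound along the straight path from $(s-T)\nu$ to $s\nu+ye_2$, and along the straight path from $s\nu+ye_2$ to $(s+T)\nu$. The velocities are $\nu\pm(y/T)e_2$. By (4.2) and (4.3), $|M|\le2\kappa^2$ on $\{y=0\}$. Using (2.3), we obtain
$$|M(x)|\le2\kappa^2+T\delta+CT^{1-b'}\le C\delta^{(b'-1)/2}\le\beta_3^3.$$
This proves (4.7).

**Step 5. A strong maximum principle.** On the vertical segment of $\mathcal C$ with $s=s^1$ and $y=y^1/2$, let $x^2$ minimize $h$ and let $\tilde x^2$ maximize $f$. By (4.7) and (4.2),
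$$-2\beta_3^3\le f(\tilde x^2)-h(x^2)\le-\tfrac\epsilon2|\tilde x^2-x^2|^2.$$
Consequently $g(x^2)\le2\beta_3^3+C(\beta_3^3/\epsilon)^{1/2}\le\beta_3$.

Put $w=f-\beta_3^3$, and let $U$ be the $r/4$-neighborhood of $x^2+[0,2\ell_3]\nu$. By (4.7), Proposition 3.1 and (4.2), respectively,
$$w\le0\ \text{ in }U,\qquad w\ge-4\epsilon d\ \text{ on }x^2+[0,\ell_3]\nu,\qquad w(x^2+\zeta e_3)\le-d.\tag{4.10}$$
We show that these three properties are incompatible.

Let $\delta_*=C_*(d/r)^a$, where $C_*\ge1$ is a large constant. Note that $d/\delta_*\le\ell_3$. We claim that
$$S^+_tw(x)\le\delta_*\quad\text{if }w(x)\ge-d\text{ and }\operatorname{dist}\big(x,\,x^2+[0,\ell_3]\nu\big)\le\zeta.\tag{4.11}$$
If not, let $x=x_0,x_1,\dots$ be an ascending chain for $w$ with step $t$ and velocities $v_0,v_1,\dots$. As long as $x_0,\dots,x_n\in U$, Lemma 2.4, (2.3) and (4.10) give
$$d\ge w(x_n)-w(x_0)\ge nt\delta_*+ct\sum_{i<n}|v_i-\nu|^{a'}.$$
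Hence $nt\le d/\delta_*$. By Hölder's inequality, for large $C_*$,
$$|x_n-x_0-nt\nu|\le(nt)^{1/a}(Cd)^{1/a'}\le Cd\,\delta_*^{-1/a}\le r/16.$$
Since $\zeta+Vt\le r/16$, the point $x_{n+1}$ also lies in $U$. The chain therefore never leaves $U$, which contradicts $nt\le d/\delta_*$. This proves (4.11).

Choose $T=nt$ with $d/(8\delta_*)\le T\le d/(4\delta_*)$. Then $\zeta/T\le C\zeta d^{a-1}r^{-a}\le C\epsilon$. Consider the points
$$x_i=x^2+\zeta e_3+it\big(\nu-\tfrac\zeta Te_3\big),\qquad0\le i\le n.$$
By (4.10), there is a last index with $w(x_i)\le-d$, and it is smaller than $n$. The step from that point raises $w$ by at most $Ct$. Every later step is controlled by (4.11) and (2.3). Therefore
$$w(x^2+T\nu)\le-d+Ct+T\delta_*+C\zeta^{b'}T^{1-b'}.$$

To bound the last term, use $T^{-1}\le Cd^{a-1}r^{-a}$, $d\le\zeta^2$, $a(b'-1)\le2$ and
$$b'+2(a-1)(b'-1)=2+\mu.$$
They give
$$\zeta^{b'}T^{1-b'}\le Cr^{-2}\zeta^{2+\mu}=C\epsilon^2\zeta^2\le C\epsilon d.$$
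Also $t\le\epsilon d$ and $T\delta_*\le d/4$. Thus $w(x^2+T\nu)\le-\frac34d+C\epsilon d$, which contradicts (4.10). ∎

## 5. Proof of Theorem 1.1

We first deduce from Theorem 4.1 that flatness controls the gradient.

**Theorem 5.1.** *For each $\eta>0$ there is $\epsilon_0>0$, depending only on $\eta,K,\Lambda,a,b$, with the following property. If $H\in\mathscr H$, $u\in AM_H(B_3)$ is $K$-Lipschitz, and $|u-e\cdot x|\le\epsilon_0$ in $B_3$, then $|Du-e|\le\eta$ almost everywhere in $B_1$.*

*Proof.* For small $\epsilon_0$ we have $|e|\le K+\frac14$. At each point $x\in B_1$ of differentiability, Lemma 2.1 gives
$$H(Du(x))\le\lim_{t\to0}S^+_tu(x)\le S^+_{1/V}u(x)\le H(e)+2V\epsilon_0.$$
If $|DH(e)|\le2\nu_0$, then (1.2) yields $|Du(x)-e|^b\le C(\epsilon_0+\nu_0)$. Fix $\nu_0\in(0,1]$ so small, in terms of $\eta$, that this proves the theorem in that case when $\epsilon_0$ is small.

Assume now that $|DH(e)|>2\nu_0$. After decreasing $\eta$, we may assume that $\eta\le\frac14$ and that $|DH(p)|\ge\nu_0$ whenever $|p-e|\le\eta$. With $N$ from Theorem 4.1, set
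$$\vartheta=\frac1{4N},\qquad\psi(t)=\eta t-t^{1+\vartheta},\qquad\phi=u-e\cdot x.$$
Choose $t_0\le\frac12$ so that $\eta/2\le\psi'\le\eta$ on $[0,t_0]$. Fix $x_0\in B_1$. We claim that, for small $\epsilon_0$,
$$\Phi(x,\xi):=\phi(x+\xi)-\phi(x)-\psi(|\xi|)-|x-x_0|^2\le0\qquad\text{for }|x-x_0|\le1,\ |\xi|\le t_0.\tag{5.1}$$
Taking $x=x_0$ in (5.1) gives $\phi(x_0+\xi)-\phi(x_0)\le\eta|\xi|$, which proves the theorem.

Suppose that $\Phi$ has a positive maximum, attained at $(\bar x,\bar\xi)$. Then
$$0<|\bar\xi|\le4\epsilon_0/\eta,\qquad|\bar x-x_0|^2\le C|\bar\xi|.$$
The class $\mathscr H$ is invariant under rotations, so we may assume that $\bar\xi=8\rho e_3$ with $\rho>0$. Define
$$u_1(y)=\frac{u(\bar x+\bar\xi+\rho y)-u(\bar x+\bar\xi)}\rho,\qquad u_2(y)=\frac{u(\bar x+\rho y)-u(\bar x)}\rho,\qquad\epsilon=\frac{\vartheta\rho^\vartheta}{48}.$$
As $\epsilon_0\to0$, both $\epsilon$ and $\rho\epsilon^{-N}$ tend to zero. In particular, $u_1$ and $u_2$ are absolute minimizers in $B_{2\epsilon^{-N}}$.

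For $|y|\le\epsilon^{-N}$ and $|z|\le4$, put $\omega=|8e_3+z|-8$. Maximality of $(\bar x,\bar\xi)$ gives
$$u_1(y+z)-u_2(y)\le e\cdot z+\frac{\psi(8\rho+\rho\omega)-\psi(8\rho)}\rho+C\sqrt\rho\,|y|+\rho|y|^2.$$
The last two terms are $O(\rho^{1/4})$. Since $2\vartheta<1/4$, their sum is at most $\epsilon^2$ when $\epsilon_0$ is small.

Next, $z_3\le\omega\le z_3+|z'|^2/8$, and so $\omega^2\ge z_3^2/2-|z'|^2/4$. Also $\psi''\le-\vartheta(12\rho)^{\vartheta-1}$ on $(0,12\rho]$. Hence
$$\frac{\psi(8\rho+\rho\omega)-\psi(8\rho)}\rho\le\psi'(8\rho)\,\omega-2\epsilon\omega^2\le\psi'(8\rho)z_3+|z'|^2-\epsilon z_3^2.$$
Thus (4.1) holds with $p=e+\psi'(8\rho)e_3$, and $|p-e|\le\eta$. This contradicts Theorem 4.1 and proves (5.1). ∎

Compactness now gives a modulus of continuity that is uniform over $\mathscr H$.

**Theorem 5.2.** *For each $\eta>0$ there is $\tau\in(0,1)$, depending only on $\eta,K,\Lambda,a,b$, with the following property. If $H\in\mathscr H$ and $u\in AM_H(B_1)$ is $K$-Lipschitz, then $u\in C^1(B_1)$ and*
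$$|Du(x)-Du(0)|\le\eta\qquad\text{for }x\in B_\tau.$$

*Proof.* It suffices to find $\tau$ such that, for each $H$ and $u$, there is a vector $e$ with $|Du-e|\le\eta/2$ almost everywhere in $B_\tau$. Applying this at every point and for every $\eta$ shows that $Du$ has a continuous representative, and the stated estimate follows.

Suppose that this fails for $H_j$, $u_j$ and $\tau=1/j$. We may assume that $u_j(0)=0$, that $u_j\to u$ uniformly in $B_1$, and that $H_j\to H_\infty$ uniformly on $\overline B_{K+2}$. By (1.2), $H_\infty$ is strictly convex. The function
$$\widetilde H(q)=\min_{|q'|\le K+2}\{H_\infty(q')+\Lambda|q-q'|\}+(|q|-K-1)_+^2$$
is strictly convex and coercive, and it equals $H_\infty$ on $\overline B_{K+1}$.

The flows of $u_j$ for $H_j$ converge to the flows of $u$ for $H_\infty$. The latter are also the flows of $u$ for $\widetilde H$, because $u$ is $K$-Lipschitz. Lemma 2.1 and the convexity criterion therefore give $u\in AM_{\widetilde H}(B_1)$.

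Let $\epsilon_0$ correspond to $\eta/2$ in Theorem 5.1. By (1.1), there are $e$ and $\rho\in(0,1/3)$ such that $|u-e\cdot x|\le\epsilon_0\rho/2$ in $B_{3\rho}$. For large $j$, Theorem 5.1 applies to $u_j(\rho x)/\rho$. It gives $|Du_j-e|\le\eta/2$ almost everywhere in $B_\rho$, a contradiction. ∎

*Proof of Theorem 1.1.* Absolute minimizers are locally Lipschitz, and the class $AM_H$ is invariant under translations and under $u\mapsto u(R\,\cdot)/R$. So (C) follows from Theorem 5.2.

If $u\in AM_H(\mathbb R^3)$ has linear growth, then it is $K$-Lipschitz for some $K$. Applying Theorem 5.2 to $u(Rx)/R$ gives $|Du-Du(0)|\le\eta$ in $B_{\tau R}$, with $\tau$ independent of $R$. Let $R\to\infty$ and then $\eta\to0$. This proves (D). ∎

## 6. Proofs of Theorem 1.2 and Corollary 1.3

*Proof of Theorem 1.2.* By translation, it suffices to estimate $|Du(x)-Du(0)|$ for a $K$-Lipschitz $u\in AM_H(B_1)$. We know that $u\in C^1$. Put $e=Du(0)$ and $\nu=DH(e)$, and rotate so that $\nu=|\nu|e_3$. Set
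$$\lambda_0=2K+\max_{\overline B_K}|DH|,\qquad\lambda_j=2^{-j}\lambda_0,\qquad\vartheta_j=\min\Big\{1,\frac{\lambda_j}{|\nu|}\Big\},\qquad A_j=\lambda_j\operatorname{diag}(1,1,\vartheta_j),$$
where $\vartheta_j=1$ if $\nu=0$. Define
$$H_j(P)=\lambda_j^{-2}\big(H(e+A_jP)-H(e)\big),\qquad G_j=\exp(H_j)-1.$$
In this proof, constants depend only on $H$ and $K$.

We first show that all $G_j$ lie in one class $\mathscr H(1,\Lambda',2,2)$. We have $DH_j(0)=\min\{1,|\nu|/\lambda_j\}e_3$. Almost everywhere in $B_4$,
$$c\operatorname{diag}(1,1,\vartheta_j^2)\le D^2H_j\le C\operatorname{diag}(1,1,\vartheta_j^2).$$
Consequently, in $B_4$,
$$|H_j|+|DH_j|\le C,\qquad|\partial_3H_j-\partial_3H_j(0)|\le C\vartheta_j.$$
If $\vartheta_j$ is below a small constant, then $\partial_3H_j(0)=1$, and so $\partial_3H_j\ge1/2$ in $B_4$. Otherwise $D^2H_j\ge cI$. In both cases
$$cI\le D^2G_j=\exp(H_j)\big(D^2H_j+DH_j\otimes DH_j\big)\le CI$$
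almost everywhere in $B_4$. Since $G_j$ is also strictly convex and coercive, the assertion follows.

Let $\tau$ be given by Theorem 5.2 for this class and $\eta=1/4$. Put $\rho_j=\lambda_0(\tau/4)^j$ and $\mathcal E_j=\rho_jA_j^{-1}B_1$. We prove by induction that
$$\mathcal E_j\subset B_1,\qquad|A_j^{-1}(Du-e)|\le1\quad\text{in }\mathcal E_j.\tag{6.1}$$
For $j=0$ this holds because $A_0=\lambda_0I$ and $\lambda_0\ge2K$.

Assume (6.1) for $j$, and define
$$u_j(x)=\rho_j^{-1}\big(u(\rho_jA_j^{-1}x)-u(0)\big)-e\cdot A_j^{-1}x.$$
This function is $1$-Lipschitz in $B_1$ and satisfies $Du_j(0)=0$. It is an absolute minimizer of $H_j$, and hence of $G_j$. Theorem 5.2 gives $|Du_j|\le1/4$ in $B_\tau$. That is, $|A_j^{-1}(Du-e)|\le1/4$ in $\tau\mathcal E_j$.

Since $\|A_{j+1}^{-1}A_j\|\le4$, we have $\mathcal E_{j+1}\subset\tau\mathcal E_j$, and (6.1) follows for $j+1$.

Finally, $\|A_j\|\le\lambda_j\le\lambda_0$. Thus $\mathcal E_j$ contains the ball of radius $(\tau/4)^j$ about the origin, and on that ball $|Du-e|\le2^{-j}\lambda_0$. This proves the theorem with $\theta=\log2/\log(4/\tau)$. ∎

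*Proof of Corollary 1.3.* The Hamiltonians $\|p\|$ and $\widetilde H(p)=\|p\|^2$ have the same absolute minimizers. For norms with the stated moduli, the inequalities of Xu–Roach [16] give
$$c\,|q-p|^b(|p|+|q|)^{2-b}\le\widetilde H(q)-\widetilde H(p)-D\widetilde H(p)\cdot(q-p)\le C\,|q-p|^a(|p|+|q|)^{2-a}$$
for $p\ne q$. Thus $\widetilde H$ satisfies (A′), and Theorem 1.1 applies. If $a=b=2$, Theorem 1.2 applies as well. ∎

## References

[1] G. Aronsson, *Extension of functions satisfying Lipschitz conditions*, Ark. Mat. 6 (1967), 551–561.

[2] S. N. Armstrong, M. G. Crandall, V. Julin and C. K. Smart, *Convexity criteria and uniqueness of absolutely minimizing functions*, Arch. Ration. Mech. Anal. 200 (2011), 405–443.

[3] S. N. Armstrong and C. K. Smart, *An easy proof of Jensen's theorem on the uniqueness of infinity harmonic functions*, Calc. Var. Partial Differential Equations 37 (2010), 381–384.

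[4] M. G. Crandall and L. C. Evans, *A remark on infinity harmonic functions*, Electron. J. Differ. Equ. Conf. 6 (2001), 123–129.

[5] M. G. Crandall, L. C. Evans and R. F. Gariepy, *Optimal Lipschitz extensions and the infinity Laplacian*, Calc. Var. Partial Differential Equations 13 (2001), 123–139.

[6] L. C. Evans and O. Savin, *$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions*, Calc. Var. Partial Differential Equations 32 (2008), 325–347.

[7] L. C. Evans and C. K. Smart, *Everywhere differentiability of infinity harmonic functions*, Calc. Var. Partial Differential Equations 42 (2011), 289–299.

[8] P. Fa, Q. Miao and Y. Zhou, *Everywhere differentiability of absolute minimizers for locally strongly convex and concave Hamiltonian $H(p)\in C^0(\mathbb R^n)$ with $n\ge3$*, arXiv:1901.10174.

[9] P. Fa, C. Wang and Y. Zhou, *Regularity of absolute minimizers for continuous convex Hamiltonians*, arXiv:1901.02379.

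[10] H. Ishii and P.-L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*, J. Differential Equations 83 (1990), 26–78.

[11] OpenAI, *Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions*, preprint, October 2026, github.com/openai/math.

[12] Y. Peres, O. Schramm, S. Sheffield and D. B. Wilson, *Tug-of-war and the infinity Laplacian*, J. Amer. Math. Soc. 22 (2009), 167–210.

[13] O. Savin, *$C^1$ regularity for infinity harmonic functions in two dimensions*, Arch. Ration. Mech. Anal. 176 (2005), 351–361.

[14] C. Wang and Y. Yu, *$C^1$-regularity of the Aronsson equation in $\mathbb R^2$*, Ann. Inst. H. Poincaré Anal. Non Linéaire 25 (2008), 659–678.

[15] K. Xu, *Infinity-harmonic functions and inverse mean curvature flow clusters*, arXiv:2607.06698.

[16] Z.-B. Xu and G. F. Roach, *Characteristic inequalities of uniformly convex and uniformly smooth Banach spaces*, J. Math. Anal. Appl. 157 (1991), 189–210.
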